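\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\er}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Multiple Meixner-Pollaczek ensembles \\ and the inhomogeneous six-vertex model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the partition function of the six-vertex model with domain wall boundary conditions and $2N$ arbitrary row and column parameters, for every anisotropy $\Delta<1$. The answer is an explicit product over pairs of parameters, multiplied by a power of one trigonometric sum if $-1\leq\Delta<1$ and by a theta function if $\Delta<-1$. In the disordered regime the estimate is uniform over the whole range $|x_i-y_j|<\gamma$ of the parameters. The proof rests on a strong Szeg\H{o} theorem for multiple Meixner-Pollaczek ensembles of mixed type.

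As an application we identify the arctic curve of the inhomogeneous model for $\Delta\leq 1/2$, along an arc that is the envelope of an explicit family of curves. No regularity is required of the parameters.
\end{abstract}

\section{Introduction}

The subject of this paper is the six-vertex model on an $N\times N$ lattice with domain wall boundary conditions \cite{Kor}, in the form where each row and each column carries its own parameter. Izergin \cite{Iz} expressed the partition function $Z_N$ as a determinant, for all values of these $2N$ parameters. Rigorous asymptotics of this determinant have been available only at or near the homogeneous point. There it is a Hankel determinant, and the predictions of \cite{Zinn} were proved by Riemann-Hilbert methods in \cite{BF,BB1,BL2}, up to an undetermined constant factor (see \cite{BB2}). One deviating parameter was considered in \cite{CP3,CPZ}, and a bounded number of them by Gorin and Liechty \cite{GL}. In the physics literature, special choices of the parameters were studied in \cite{KZ}, and slowly varying ones by St\'ephan \cite{Ste}.

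When a positive fraction of the parameters deviates, orthogonal polynomials have to be replaced by multiple orthogonal polynomials. Bender, Delvaux and Kuijlaars \cite{BDK} worked this out for rows of two kinds. They analyzed the free fermion line, where one meets multiple Meixner-Pollaczek polynomials and where $Z_N$ is a simple product. They also posed the problem of the large $N$ analysis of the general inhomogeneous model.

We solve this problem for all $\Delta<1$ and for arbitrary parameters in both directions. We use neither an equilibrium problem nor a Riemann-Hilbert problem. The starting point is that, after a change of scale, the weight function of the model has the same tails as the Meixner-Pollaczek weight. Hence $Z_N$ is an explicit product times the expectation of a multiplicative statistic in a multiple Meixner-Pollaczek ensemble. Positivity of this ensemble lets us discard everything outside a small neighborhood of the origin. In that neighborhood the ensemble turns out to depend on its $2N$ parameters through a single number, up to a small error.

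Comparison with a solvable weight has been used before for the homogeneous model, in the Fredholm determinant formulas of \cite{Sla,CP1} and in the estimates of \cite{BL1,LZ}. In that case the kernel is that of an orthogonal projection. This is no longer true here, and the main work is to obtain estimates that hold however the parameters are placed.

Our application is to the arctic curve. For the homogeneous model this curve was predicted in \cite{CP3,CPZ,CS}. It was established by Aggarwal \cite{Agg} at the ice point, and by Liao and Zhang \cite{LZ} for weights $a,b\leq c$, together with the fluctuations; Bufetov \cite{Buf} has announced the full limit shape for $\Delta\leq1/2$, $\Delta\neq-1$. For slowly varying parameters the curve was derived in \cite{Ste} by non-rigorous arguments. We prove an arctic curve theorem for arbitrary parameters and $\Delta\leq1/2$, by combining our asymptotics with the probe path of \cite{LZ}. The regimes $\Delta\geq1$ are not treated in this paper.

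\section{Statement of results}

\subsection{The inhomogeneous six-vertex model}

We number the rows of the lattice from bottom to top and the columns from right to left. Marking the edges whose arrow points up or to the right turns a configuration into $N$ up-right paths. The $n$th path enters at the left end of row $n$ and leaves at the top of column $n$. Paths share no edges and do not cross, but two of them may touch at a vertex.

Row $i$ has a real parameter $x_i$ and column $j$ a real parameter $y_j$. With $t=x_i-y_j$, the vertex $(i,j)$ has weight
\[
a(t)=S(\gamma-t),\qquad b(t)=S(\gamma+t),\qquad\text{or}\qquad c=S(2\gamma).
\]
The weight is $a$ if the vertex is on no path or on two paths, $b$ if one path goes straight through it, and $c$ if one path turns there. The anisotropy $\Delta=(a^2+b^2-c^2)/(2ab)$ does not depend on $t$, and there are three regimes with $\Delta<1$:
\[
\begin{array}{llll}
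\text{disordered:} & S(t)=\sin t, & 0<\gamma<\pi/2, & \Delta=-\cos2\gamma,\\
\text{critical:} & S(t)=t, & \gamma>0, & \Delta=-1,\\
\text{antiferroelectric:} & S(t)=\sinh t, & \gamma>0, & \Delta=-\cosh 2\gamma.
\end{array}
\]
We call the parameters \emph{admissible} if $|x_i-y_j|<\gamma$ for all $i,j$, so that all weights are positive, and \emph{$\delta$-separated} if $|x_i-y_j|\leq\gamma-\delta$ for all $i,j$. The partition function $Z_N$ is the sum over all configurations of the product of the vertex weights. The Izergin-Korepin formula \cite{Iz} reads
\begin{equation}\label{IK}
Z_N=\frac{\prod_{i,j}a(x_i-y_j)b(x_i-y_j)}{\prod_{i<j}S(x_i-x_j)S(y_j-y_i)}\,
\det\big(\varphi(x_i-y_j)\big)_{i,j=1}^N,\qquad \varphi=\frac{c}{ab}.
\end{equation}

Throughout we put
\begin{equation}\label{defP}
p=\frac{\pi}{2\gamma},\qquad P=\sum_{j=1}^N\left(e^{2ipx_j}+e^{2ipy_j}\right).
\end{equation}
A common shift of all parameters changes neither the model nor $|P|$. We call the parameters \emph{centered} if $\max x_i+\min x_i+\max y_j+\min y_j=0$. In that case
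\begin{equation}\label{centered}
|x_i+y_j|\leq\tfrac12\max_{k,l}(x_k-y_l)+\tfrac12\max_{k,l}(y_l-x_k).
\end{equation}
So centered admissible parameters satisfy $|x_i|+|y_j|<\gamma$ and
\begin{equation}\label{ReP}
\Re P=2\sum_{j=1}^N\cos p(x_j+y_j)\cos p(x_j-y_j)>0.
\end{equation}
If they are also $\delta$-separated, then $|P|\geq\Re P\geq 2N\sin^2p\delta$.

\subsection{Asymptotics of the partition function}

Let $\vartheta_1,\vartheta_4$ be the Jacobi theta functions with nome $e^{-\pi p}$. We define
\[
\Theta(t)=\frac{\sin pt}{p}\quad\text{if }-1\leq\Delta<1,\qquad
\Theta(t)=\frac{\vartheta_1(pt)}{p\,\vartheta_1'(0)}\quad\text{if }\Delta<-1,
\]
so that $\Theta(\gamma+t)=\Theta(\gamma-t)$, and
\begin{equation}\label{defFG}
G(t)=\frac{\Theta(t)}{S(t)},\qquad F(t)=\frac{a(t)b(t)}{\Theta(\gamma+t)}=\frac{b(t)}{G(\gamma-t)}.
\end{equation}
The function $G$ is even, analytic and positive on $(-2\gamma,2\gamma)$, and $G(0)=1$. The leading behavior of $Z_N$ is given by the product
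\begin{equation}\label{defZhat}
\widehat Z_N=\prod_{i,j=1}^NF(x_i-y_j)\prod_{i<j}G(x_i-x_j)\,G(y_i-y_j).
\end{equation}
In the disordered regime we have $p>1$, and we put
\begin{equation}\label{defkappa}
\kappa=\frac1{12}-\frac1{6p(p-1)},\qquad k(s)=\coth\frac{s}{2p}-\coth\frac s{2(p-1)},
\end{equation}
\begin{equation}\label{defC}
\log C_\gamma=\int_0^\infty\left(\frac{k(s)^2}4-\frac1{4\sinh^2(s/2)}-\kappa e^{-s}\right)\frac{\ud s}s.
\end{equation}
In the critical regime we put $\kappa=1/12$ and $k(s)=2/s$. Then \eqref{defC} gives $C_\gamma=e^{-\zeta'(-1)}$.

\begin{theorem}\label{thm:D} (Disordered and critical regimes)
\begin{itemize}
\item[\rm(a)] In the disordered regime there are $C,\epsilon>0$, depending only on $\gamma$, such that
\begin{equation}\label{main}
\left|\log\frac{Z_N}{C_\gamma\,|P|^\kappa\,\widehat Z_N}\right|\leq C|P|^{-\epsilon}
\end{equation}
for all $N$ and all admissible parameters with $|P|\geq1$.
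\item[\rm(b)] In the critical regime the left-hand side of \eqref{main} tends to zero as $|P|\to\infty$, uniformly over all $N$ and all admissible parameters.
\end{itemize}
In both regimes $\log(Z_N/\widehat Z_N)$ is uniformly bounded for $|P|\leq1$.
\end{theorem}

\begin{theorem}\label{thm:AF} (Antiferroelectric regime)
Let
\[
\omega=p\sum_{j=1}^N(\gamma+x_j-y_j),\qquad C_\gamma=\frac2{\vartheta_4(0)}\prod_{l=1}^\infty\left(1+e^{-4\gamma l}\right)^2.
\]
There are $C,\epsilon>0$, depending only on $\gamma$, such that for all $N$ and all centered admissible parameters,
\[
0\leq\log\frac{C_\gamma\,\vartheta_4(\omega)\,\widehat Z_N}{Z_N}\leq Ce^{-\epsilon\Re P}.
\]
\end{theorem}

Theorems \ref{thm:D} and \ref{thm:AF} will be proved in Section \ref{sec:Z}. For $\delta$-separated parameters the relative errors are $\cO(N^{-\epsilon})$, $o(1)$ and $\cO(e^{-\epsilon N})$ in the three regimes. If in addition the empirical measures of the $x_i$ and the $y_j$ converge to $\mu$ and $\nu$, then $N^{-2}\log Z_N$ tends to
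\[
\iint\log F(x-y)\ud\mu(x)\ud\nu(y)+\frac12\iint\log G(x-y)\,\big(\mathrm d\mu(x)\ud\mu(y)+\mathrm d\nu(x)\ud\nu(y)\big).
\]

\begin{remark}
In the model of \cite{BDK} one has $x_i-y_j=t_1$ in $n_1$ rows and $x_i-y_j=t_2$ in the other $n_2$ rows. For every $\gamma\in(0,\pi/2)$ and fixed $t_1,t_2\in(-\gamma,\gamma)$ we obtain, uniformly in $n_1$,
\[
Z_N=C_\gamma\,F(t_1)^{n_1N}F(t_2)^{n_2N}G(t_1-t_2)^{n_1n_2}
\left|N+n_1e^{2ipt_1}+n_2e^{2ipt_2}\right|^\kappa\left(1+\cO(N^{-\epsilon})\right).
\]
For $t_1=t_2=t$ this is the formula of \cite{BF}, with the factor $(N\cos pt)^\kappa$ noted in \cite{BB2}. At the ice point $\gamma=\pi/3$, $t=0$ we get $\kappa=-5/36$ and $2^\kappa C_\gamma\approx0.7747$, in agreement with the asymptotics of the number of alternating sign matrices.
\end{remark}

\subsection{Multiple Meixner-Pollaczek ensembles}

Theorem \ref{thm:D} is a special case of a general result. Let
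\[
w(u)=\frac1{2\pi}\left|\Gamma\left(\tfrac12+iu\right)\right|^2=\frac1{2\cosh\pi u}
\]
be the Meixner-Pollaczek weight with $\lambda=1/2$. Let $\alpha_1,\dots,\alpha_N$ and $\beta_1,\dots,\beta_N$ be real numbers with $|\alpha_i-\beta_j|<\pi$ for all $i,j$. The function
\begin{equation}\label{ensemble}
\det\left(e^{\alpha_iu_k}\right)_{i,k=1}^N\,\det\left(e^{-\beta_ju_k}\right)_{j,k=1}^N\,\prod_{k=1}^Nw(u_k)
\end{equation}
has constant sign on $\er^N$, since real exponentials form a Chebyshev system. We normalize it to a probability density, by taking a limit if some parameters coincide. If the $\beta_j$ are equal and the $\alpha_i$ take two values, its average characteristic polynomial is a multiple Meixner-Pollaczek polynomial as in \cite{BDK}. For bounded real $f$ we write
\[
\Phi(f)=\log\E\exp\sum_{k=1}^Nf(u_k),
\]
and for integrable $f$ we write $\hat f(s)=\frac1{2\pi}\int f(u)e^{-isu}\ud u$.

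\begin{theorem}\label{thm:Szego} (Strong Szeg\H{o} theorem)
Let $f$ be real and continuous, with $|f(u)|\leq C_0e^{-c_0|u|}$ for some $C_0,c_0>0$, with $\hat f\in L^1$ and with $\int|s||\hat f(s)|^2\ud s<\infty$. Put $P=\sum_j(e^{i\alpha_j}+e^{i\beta_j})$. Then
\begin{equation}\label{szego}
\Phi(f)=2\hat f(0)\log|P|+\int_0^\infty\left(\frac{\Re\hat f(s)}{\sinh(s/2)}-\frac{2\hat f(0)e^{-s}}s+s|\hat f(s)|^2\right)\ud s+o(1)
\end{equation}
as $|P|\to\infty$, uniformly in $N$, $\alpha_i$ and $\beta_j$. If $f$ is analytic and exponentially decaying in a strip around $\er$, then the error is $\cO(|P|^{-\epsilon})$ for some $\epsilon>0$. For bounded $|P|$ the quantity $\Phi(f)$ is uniformly bounded.
\end{theorem}

Theorem \ref{thm:Szego} will be proved in Section \ref{sec:Szego}.

\subsection{The arctic curve}

Now choose a configuration at random, with probability proportional to its weight. Let $\Gamma$ be its first path, which bounds the empty region in the lower right corner. For $\xi$ in the interval $(\max x_i,\ \gamma+\min y_j)$ we put
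\begin{equation}\label{defuv}
u_i=\xi-x_i,\qquad v_j=\gamma+y_j-\xi,\qquad \chi(u)=\frac{c}{S(u)S(2\gamma-u)},
\end{equation}
\[
H_\xi(i,j)=\sum_{k\leq i}\chi(u_k)+\sum_{l\leq j}\chi(v_l),\qquad
m(\xi)=-\sum_{k=1}^N\frac{G'(u_k)}{G(u_k)}-\sum_{l=1}^N\frac{G'(v_l)}{G(v_l)},
\]
and $L_\xi=(H_\xi-m(\xi))/N$. The next theorem says that $\Gamma$ follows the envelope of the curves $L_\xi=0$.

\begin{theorem}\label{thm:arctic} (Arctic curve)
Fix $\gamma$ and $\delta,\eta>0$, and let the parameters be $\delta$-separated. If $\Delta>1/2$, assume in addition that $y_j-x_i\leq2\pi-5\gamma-\delta$ for all $i,j$. Then with probability tending to one as $N\to\infty$, uniformly in the parameters, the following hold for all $\xi\in[\max x_i+\delta,\ \gamma+\min y_j-\delta]$.
\begin{itemize}
\item[\rm(a)] Every vertex with $L_\xi<-\eta$ is empty.
\item[\rm(b)] The path $\Gamma$ contains a vertex with $|L_\xi|+|\partial_\xi L_\xi|\leq\eta$.
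\end{itemize}
Moreover, any two vertices of the lattice that satisfy the inequality in {\rm(b)} are at distance at most $C\eta N$, where $C$ depends only on $\gamma$ and $\delta$.
\end{theorem}

Theorem \ref{thm:arctic} will be proved in Section \ref{sec:arctic}. The other three corners follow by the symmetries of the square.

\begin{remark}
Suppose that the empirical measures of the points $(i/N,x_i)$ and $(j/N,y_j)$ converge. This covers slowly varying, periodic, block and i.i.d.\ parameters. Then $L_\xi$ converges, with its $\xi$-derivative, to a function on the unit square. By the theorem, the equations $L_\xi=\partial_\xi L_\xi=0$ have exactly one solution in the limit. It depends continuously on $\xi$, and the monotone path $\Gamma/N$ converges along the arc that it traces.

For homogeneous parameters the curves $L_\xi=0$ are straight lines, as in \cite{CS}. For periodic parameters the arc runs all the way from the bottom side to the right side. Indeed, as $\xi\downarrow\max x_i$ we have $\chi(u_k)\to\infty$ in a positive fraction of the rows while $m(\xi)/N$ stays bounded, and similarly at the other end. For general parameters the arc may be only a part of the boundary of the frozen corner, and we make no claim about the rest.
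\end{remark}

\subsection{Outline of the paper}

In Section \ref{sec:Szego} we estimate the kernel of the ensemble \eqref{ensemble} and prove Theorem \ref{thm:Szego}. In Section \ref{sec:Z} we deduce Theorem \ref{thm:D} and prove Theorem \ref{thm:AF} by a simpler discrete argument. Section \ref{sec:arctic} contains the proof of Theorem \ref{thm:arctic}. The letters $C$ and $\epsilon$ denote positive constants that may change from line to line. They never depend on $N$ or on the row and column parameters.

\section{Proof of Theorem \ref{thm:Szego}}\label{sec:Szego}

Since the estimates are uniform, we may assume by continuity that the $\alpha_i$ are distinct and that the $\beta_j$ are distinct. After a common shift, as in \eqref{centered}, we have $|\alpha_i|+|\beta_j|<\pi$ for all $i,j$. We write
\[
X_j=e^{i\alpha_j},\qquad Y_j=e^{i\beta_j},\qquad P=Qe^{i\theta},\qquad Q=|P|,\qquad |\theta|<\pi/2.
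\]

\subsection{The correlation kernel}

Let $A$ be the matrix with entries
\begin{equation}\label{defA}
A_{ij}=\int_\er e^{(\alpha_i-\beta_j)u}w(u)\ud u=\frac1{2\cos\frac{\alpha_i-\beta_j}2}=\frac{X_i^{1/2}Y_j^{1/2}}{X_i+Y_j}.
\end{equation}
By Andr\'eief's identity,
\begin{equation}\label{andreief}
e^{\Phi(f)}=\det\left(\int_\er e^{(\alpha_i-\beta_j)u}e^{f(u)}w(u)\ud u\right)_{i,j=1}^N\Big/\det A.
\end{equation}
If $f$ is supported on a bounded interval $I$, this is the Fredholm determinant $\det(1+(e^f-1)K)$ on $L^2(I)$, where
\[
K(u,v)=\sqrt{w(u)w(v)}\sum_{i,j}e^{\alpha_iu}(A^{-1})_{ji}\,e^{-\beta_jv}.
\]
We introduce the rational functions
\[
R(r)=\prod_{j=1}^N\frac{r-Y_j}{r+X_j},\qquad \tilde R(s)=\prod_{j=1}^N\frac{s-X_j}{s+Y_j},
\]
and the transform
\begin{equation}\label{defT}
\cT[h](u,v)=\int_0^\infty\!\!\int_0^\infty\frac{h(r,s)}{r+s}\,r^{-\frac12-iu}s^{-\frac12+iv}\ud r\ud s
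=\iint_{\er^2}\frac{h(e^\sigma,e^\tau)\,e^{-iu\sigma+iv\tau}}{2\cosh\frac{\sigma-\tau}2}\ud\sigma\ud\tau.
\end{equation}

\begin{lemma}\label{lem:kernel}
We have $K(u,v)=\frac1{2\pi^2}\sqrt{\cosh\pi u\cosh\pi v}\;T(u,v)$, where $T=\cT[1-R(r)\tilde R(s)]$.
\end{lemma}

\begin{proof}
Border the Cauchy matrix $\mathcal C=(1/(X_i+Y_j))$ with $X_0=s$ and $Y_0=r$. The ratio of the two Cauchy determinants is a Schur complement, so
\[
\frac1{r+s}-\sum_{i,j}\frac{(\mathcal C^{-1})_{ji}}{(r+X_i)(s+Y_j)}=\frac{R(r)\tilde R(s)}{r+s}.
\]
Now use $\int_0^\infty r^{-1/2-iu}(r+X)^{-1}\ud r=\pi X^{-1/2-iu}/\cosh\pi u$, valid for $|\arg X|<\pi$, together with \eqref{defA}.
\end{proof}

The next lemma is the reason why only $P$ matters. Its proof is Robertson's criterion \cite{Rob} for functions that are convex in one direction.

\begin{lemma}\label{lem:R}
Let $\Psi=\log(R/R(0))$ in the unit disk, with $\Psi(0)=0$. Then $\Psi'(0)=-\bar P$, and for $0\leq r<1$,
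\begin{equation}\label{Psi}
\Re\Psi'(r)<0,\qquad \frac{Q(1-r)}8\leq|\Psi'(r)|\leq\frac{2Q}{(1-r)^3},\qquad|\Psi''(r)|\leq\frac{4|\Psi'(r)|}{1-r}.
\end{equation}
For $r>0$ we have $R(r)=R(0)\overline{R(1/r)}$ and $|R(r)|\leq1$. The same holds for $\tilde R$. Finally, $|R(0)|=1$ and $R(0)\tilde R(0)=1$.
\end{lemma}

\begin{proof}
Choose $\beta_*$ with $\max|\beta_j|<\beta_*<\pi-\max|\alpha_i|$, and put $q(r)=1-2r\cos\beta_*+r^2$. By partial fractions, $h=-q\Psi'$ equals
\[
\sum_{j=1}^N\left[(\cos\beta_j-\cos\beta_*)\frac{Y_j+r}{Y_j-r}+(\cos\alpha_j+\cos\beta_*)\frac{X_j-r}{X_j+r}-i(\sin\alpha_j+\sin\beta_j)\right].
\]
The coefficients of the two fractions are positive. Hence $\Re h>0$ in the unit disk, and $h(0)=\bar P$. The Schwarz-Pick lemma gives $|h'/h|\leq2/(1-r^2)$ on $[0,1)$, and by integration
\[
Q\,\frac{1-r}{1+r}\leq|h(r)|\leq Q\,\frac{1+r}{1-r}.
\]
On $[0,1)$ we also have $(1-r)^2\leq q\leq4$ and $|q'/q|\leq2/(1-r)$. This proves \eqref{Psi}.

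The identities in the lemma follow from $|X_j|=|Y_j|=1$. The bound $|R|\leq1$ follows on $[0,1]$ from \eqref{Psi}, and on $[1,\infty)$ by the symmetry. Interchanging the $\alpha_j$ with the $\beta_j$ turns $R$ into $\tilde R$ and leaves $P$ unchanged.
\end{proof}

\subsection{Estimates for the kernel}

Put $E(u)=Q^{iu}\,\Gamma(\frac12-iu)$ and
\[
T_0(u,v)=e^{\theta(u-v)}\,\frac{E(u)E(-v)-E(-u)E(v)}{i(u-v)}.
\]

\begin{lemma}\label{lem:T}
For $|\Im u|\leq1/16$ and real $v$,
\begin{itemize}
\item[\rm(a)] $|T(u,v)|\leq C(1+Q)$;
\item[\rm(b)] $|T(u,v)-T_0(u,v)|\leq Ce^{\pi(|u|+|v|)/2}\,Q^{-1/6}$ if $Q\geq8$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Lemma \ref{lem:R} gives $|R(r)-R(0)|\leq C(1+Q)r$ and $|R(r)-1|\leq C(1+Q)/r$ for all $r>0$, and likewise for $\tilde R$. With $r=e^\sigma$ and $s=e^\tau$ it follows that
\[
|1-R(r)\tilde R(s)|\leq C(1+Q)\min\left(1,\ r+s,\ \tfrac1r+\tfrac1s\right)\leq C(1+Q)\,e^{(|\sigma-\tau|-|\sigma|)/4}.
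\]
The remaining factor in \eqref{defT} has modulus at most $e^{|\sigma|/16-|\sigma-\tau|/2}$, and (a) follows.

(b) Let $R_0(r)=R(0)e^{-\bar Pr}+e^{-P/r}$, and define $\tilde R_0$ in the same way. Both are bounded by $2$ on $(0,\infty)$, because $\Re P>0$. We have $1-R\tilde R=h_0-h_1-h_2$, where
\begin{align*}
h_0&=1-e^{-\bar P(r+s)}-e^{-P(1/r+1/s)},\\
h_1&=R(0)e^{-\bar Pr-P/s}+\tilde R(0)e^{-\bar Ps-P/r},\\
h_2&=(R-R_0)(r)\,\tilde R(s)+R_0(r)\,(\tilde R-\tilde R_0)(s).
\end{align*}

\emph{The term $h_0$.} Substitute $s=rt$. With $z=-i(u-v)$, the integral over $r$ has the form
\[
\int_0^\infty\left(1-e^{-A_1r}-e^{-A_2/r}\right)r^{z-1}\ud r=-\Gamma(z)A_1^{-z}-\Gamma(-z)A_2^{z},
\]
where $A_1=\bar P(1+t)$ and $A_2=P(1+t)/t$. It remains to integrate against $t^{-1/2+iv}(1+t)^{-1}\ud t$. This gives two beta integrals, and the result is $\cT[h_0]=T_0$.

\emph{The term $h_1$.} Rotating both variables by the angle $\theta$ gives $\cT[e^{-\bar Pr-P/s}]=e^{\theta(u-v)}\cT[e^{-Qr-Q/s}]$. Since $r+s\geq s$, the last transform is bounded by
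\[
\int_0^\infty e^{-Qr}r^{-1/2+\Im u}\ud r\int_0^\infty e^{-Q/s}s^{-3/2}\ud s\leq CQ^{-15/16}.
\]
The other half of $h_1$ is treated in the same way, using $r+s\geq r$.

\emph{The term $h_2$.} The function $R$ need not be close to $R_0$ pointwise, but we claim that
\begin{equation}\label{weak}
\left|\int_0^\rho(R-R_0)(r)\,\frac{\ud r}r\right|\leq CQ^{-1/6}\rho^{1/4},\qquad 0<\rho\leq1.
\end{equation}
An integration by parts shows that $e^{-P/r}$ contributes at most $2\rho/Q$. Let $J(\rho)$ be the contribution of $R(r)-R(0)e^{-\bar Pr}$. By \eqref{Psi} we have $|\Psi(r)+\bar Pr|\leq CQr^2$ for $r\leq1/2$. As $\Psi(r)$ and $-\bar Pr$ lie in the closed left half-plane, $|R(r)-R(0)e^{-\bar Pr}|\leq CQr^2$. This bound is trivial for $1/2\leq r\leq1$. Thus $|J(\rho)|\leq CQ\rho^2$.

We also have $|J(\rho)|\leq CQ^{-1/3}$. To see this, put $r_0=Q^{-2/3}$ and $r_1=1-Q^{-1/3}$. The part of the integral in $[0,r_0]$ has just been estimated, and the part in $[r_1,1]$ is bounded by $CQ^{-1/3}$ trivially. On a subinterval of $[r_0,r_1]$, the integral of $e^{-\bar Pr}/r$ is at most $2/(Qr_0)$ in modulus. For the integral of $R(r)/r$ we write $R/r=R'\psi$ with $\psi=1/(r\Psi')$, and we integrate by parts. By \eqref{Psi},
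\[
|\psi|\leq\frac8{Qr(1-r)},\qquad|\psi'|\leq\frac C{Qr^2(1-r)^2},
\]
and since $|R|\leq1$ we again get $CQ^{-1/3}$. Finally $\min(Q^{-1/3},Q\rho^2)\leq Q^{-1/6}\rho^{1/4}$, which proves \eqref{weak}.

Both $R$ and $R_0$ have the symmetry in Lemma \ref{lem:R}. So $\sigma\mapsto(R-R_0)(e^\sigma)$ has, on each of the half-lines $\pm\sigma>0$, a primitive bounded by $CQ^{-1/6}e^{-|\sigma|/4}$. The same is true for $\tilde R-\tilde R_0$. In \eqref{defT} we integrate the first half of $h_2$ by parts in $\sigma$ and the second half by parts in $\tau$, on each half-line separately. The factors $\tilde R$ and $R_0$ are bounded, and we obtain $|\cT[h_2]|\leq C(1+|u|+|v|)Q^{-1/6}$.
\end{proof}

We pass from pointwise bounds to operator bounds by means of the following observation.

\begin{remark}\label{rem:taylor}
Let $I$ be an interval of length $1/16$ with midpoint $u_0$, and let $I'$ be a bounded interval. Suppose that a kernel is analytic in $u$ and bounded by $M_0$ for $|u-u_0|\leq1/16$ and $v\in I'$. Taylor expansion in $u$ writes the operator from $L^2(I')$ to $L^2(I)$ as a sum of rank one operators, with norms at most $2^{-k}M_0|I'|^{1/2}$, $k\geq0$. So its $k$th singular value is $\cO(2^{-k}M_0|I'|^{1/2})$.
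\end{remark}

\subsection{Truncation}

Let $f_M=f\,\mathbf 1_{[-M,M]}$ and $L=\log(Q+3)$.

\begin{lemma}\label{lem:trunc}
If $|f(u)|\leq C_0e^{-c_0|u|}$, then $|\Phi(f)|\leq CL$, and $|\Phi(f)-\Phi(f_M)|\leq C(L+M)e^{-c_0M}$ for all $M\geq0$.
\end{lemma}

\begin{proof}
Let $N_n$ be the number of points in $I_n=[n/16,(n+1)/16)$, and put $L_n=L+|n|$. By Lemma \ref{lem:T}(a) and Remark \ref{rem:taylor}, the singular values of $K$ on $L^2(I_n)$ satisfy $s_k\leq e^{CL_n}2^{-k}$. Hence for $\lambda\geq0$,
\[
\E e^{\lambda N_n}=\det\big(1+(e^\lambda-1)K\big)\leq\prod_k(1+e^\lambda s_k)\leq\exp\big(C(\lambda+L_n)^2\big).
\]
For $\lambda\leq L_n$, Jensen's inequality gives $\E e^{\lambda N_n}\leq(\E e^{L_nN_n})^{\lambda/L_n}$. Therefore
\[
\log\E e^{\lambda N_n}\leq C\lambda(\lambda+L_n)\qquad\text{for all }\lambda\geq0.
\]

Suppose that $|h|\leq c_n$ on $I_n$, and let $\Lambda=\sum c_n$. H\"older's inequality with exponents $\Lambda/c_n$ bounds $\Phi(\pm h)$ from above. Since $\Phi$ is convex and $\Phi(0)=0$, we also have $\Phi(h)\geq-\Phi(-h)$. Thus
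\[
|\Phi(h)|\leq C\sum_nc_n(\Lambda+L+|n|).
\]
Taking $h=f$ proves the first claim. Taking $h=f_M+\lambda(f-f_M)$ shows that the convex function $\lambda\mapsto\Phi(f_M+\lambda(f-f_M))$ is bounded by $C(L+M)$ for $|\lambda|\leq e^{c_0M}$. Its values at $\lambda=0$ and $\lambda=1$ therefore differ by at most $2C(L+M)e^{-c_0M}$.
\end{proof}

\subsection{A model determinant}

Let $H^2$ be the Hardy space of the upper half-plane, and $\Pi$ the orthogonal projection of $L^2(\er)$ onto it. Consider the Blaschke product
\[
B_m(u)=\prod_{n=0}^{m-1}\frac{n+\frac12+iu}{n+\frac12-iu}=e^{2i\phi_m(u)},\qquad\phi_m(u)=\sum_{n=0}^{m-1}\arctan\frac u{n+\frac12}.
\]
Let $\Pi_m=B_m\Pi\bar B_m$ be the projection onto $B_mH^2$. Conjugation by $e^{i\phi_m}$ turns the projection $\Pi-\Pi_m$, which has rank $m$, into the projection with kernel
\[
K_m(u,v)=\frac{\sin(\phi_m(u)-\phi_m(v))}{\pi(u-v)}.
\]
We put $\Phi_m(f)=\log\det(1+(e^f-1)K_m)$. This is the logarithm of the determinant of the compression of $e^f$ to the range of $K_m$.

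\begin{lemma}\label{lem:model}
Under the assumptions of Theorem \ref{thm:Szego}, formula \eqref{szego} holds with $\Phi_m(f)$ in place of $\Phi(f)$ and $m$ in place of $|P|$. In the analytic case the error is $\cO(m^{-\epsilon})$.
\end{lemma}

\begin{proof}
We use B\"ottcher's version of the Borodin-Okounkov formula for model spaces \cite{Bot}, and recall its derivation along the lines of \cite{BW}. Let
\[
f_+(u)=\int_0^\infty\hat f(s)e^{isu}\ud s,\qquad f_-=\bar f_+,\qquad g_\pm=e^{f_\pm},\qquad U=g_+/g_-.
\]
Write $W(h)=\Pi h\Pi$, acting on $H^2$. The Hankel operator $\mathcal H=(1-\Pi)U\Pi$ is Hilbert-Schmidt, because $\iint|U(u)-U(v)|^2(u-v)^{-2}\ud u\ud v\leq C\int|s||\hat f(s)|^2\ud s$. Since $|U|=1$,
\[
\mathcal A:=1-\mathcal H^*\mathcal H=W(U)^*W(U)=e^{W(f_-)}e^{-W(f_+)}e^{-W(f_-)}e^{W(f_+)}.
\]
The Helton-Howe-Pincus formula states that $\det(e^Xe^Ye^{-X}e^{-Y})=e^{\operatorname{tr}[X,Y]}$ if $[X,Y]$ is of trace class. It gives $\log\det\mathcal A=-\int_0^\infty s|\hat f(s)|^2\ud s$.

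Next, $\mathcal A^{-1}=W(g_+^{-1})W(e^f)W(g_+^{-1})^*$. The operator $W(g_+^{-1})$ leaves $B_mH^2$ invariant, and its compression to $H^2\ominus B_mH^2$ has the eigenvalues $g_+(i(n+\frac12))^{-1}$, $0\leq n<m$. By Jacobi's theorem on complementary minors, the compression of $\mathcal A^{-1}$ to this space has determinant $\det(1-\Pi_m\mathcal H^*\mathcal H\Pi_m)/\det\mathcal A$. Consequently
\begin{equation}\label{BO}
\Phi_m(f)=\sum_{n=0}^{m-1}2\Re f_+\big(i(n+\tfrac12)\big)+\int_0^\infty s|\hat f(s)|^2\ud s+\log\det(1-\Pi_m\mathcal H^*\mathcal H\Pi_m).
\end{equation}
By Frullani's integral, the sum in \eqref{BO} is
\[
\int_0^\infty\Re\hat f(s)\,\frac{1-e^{-ms}}{\sinh(s/2)}\ud s
=2\hat f(0)\log m+\int_0^\infty\left(\frac{\Re\hat f(s)}{\sinh(s/2)}-\frac{2\hat f(0)e^{-s}}s\right)\ud s+\cO\left(\frac1m\right).
\]
The points $i(n+\frac12)$ violate the Blaschke condition, so $\Pi_m\to0$ strongly. Hence the Hilbert-Schmidt norm $\|\mathcal H\Pi_m\|_2$ tends to zero, and the last term in \eqref{BO} is $\cO(\|\mathcal H\Pi_m\|_2^2)=o(1)$.

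In the analytic case we note that
\[
\|\mathcal H\Pi_m\|_2^2=\int_0^\infty s|\hat h(-s)|^2\ud s,\qquad h=(U-1)B_m.
\]
The function $U=e^{2f_+-f}$ extends to a strip $0\leq\Im u\leq\eta$ with $0<\eta<1/4$. On the line $\Im u=\eta$ we have $|U-1|\leq C/(1+|u|)$, since $f_+$ is the Cauchy transform of $f$. For real $u$,
\[
|B_m(u+i\eta)|^2\leq\exp\left(-\sum_{n=0}^{m-1}\frac{4\eta(n+\frac12)}{(n+\frac12+\eta)^2+u^2}\right)\leq C\left(\frac{1+|u|}m\right)^{4\eta}.
\]
Shifting the contour and using Plancherel's theorem, we get $\int_0^\infty e^{2\eta s}|\hat h(-s)|^2\ud s\leq Cm^{-4\eta}$. So $\|\mathcal H\Pi_m\|_2^2=\cO(m^{-4\eta})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Szego}}

The statement for bounded $Q$ is contained in Lemma \ref{lem:trunc}. Let $Q$ be large, and put $m=\lfloor Q\rfloor$ and $M=\lceil(\log Q)/120\rceil$.

Write $E(\pm u)=(\pi/\cosh\pi u)^{1/2}e^{\pm i\phi(u)}$ with $\phi(0)=0$. Then
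\[
\frac{\sqrt{\cosh\pi u\cosh\pi v}}{2\pi^2}\,T_0(u,v)=e^{\theta(u-v)}\,\frac{\sin(\phi(u)-\phi(v))}{\pi(u-v)}.
\]
In terms of the digamma function $\psi$,
\[
\phi'(u)=\log Q-\tfrac12\sum_\pm\psi(\tfrac12\pm iu),\qquad\phi_m'(u)-\phi'(u)=\tfrac12\sum_\pm\psi(m+\tfrac12\pm iu)-\log Q.
\]
For $|\Re u|\leq M+1$ and $|\Im u|\leq1/16$ this gives $\phi_m'-\phi'=\cO(M/Q)$ and $|\Im\phi|\leq\frac1{16}\log Q+C\log(M+2)$. Replacing $\phi$ by $\phi_m$ therefore changes the sine kernel by $\cO(Q^{-1/2})$. Together with Lemmas \ref{lem:kernel} and \ref{lem:T}(b) we obtain
\[
\left|e^{-\theta(u-v)}K(u,v)-K_m(u,v)\right|\leq Ce^{3\pi M}Q^{-1/6}
\]
for these $u$ and for $v\in[-M,M]$. By Remark \ref{rem:taylor}, applied to $32M$ intervals, this difference has trace norm at most $Ce^{10M}Q^{-1/6}\leq CQ^{-1/12}$ on $L^2[-M,M]$.

Let $g_M=e^{f_M}$. With respect to the range and the kernel of $K_m$, the operator $1+(g_M-1)K_m$ is triangular. Its diagonal blocks are $K_mg_MK_m\geq e^{-C_0}$ and the identity. So its inverse is bounded by a constant, and the same holds on the invariant subspace $L^2[-M,M]$. Conjugation by $e^{\theta u}$ does not change a determinant. We conclude that
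\[
\Phi(f_M)=\Phi_m(f_M)+\cO(Q^{-1/12}).
\]
The lower bound on the compression also gives
\[
|\Phi_m(f)-\Phi_m(f_M)|\leq C\int_{|u|>M}|f(u)|K_m(u,u)\ud u\leq Ce^{-c_0M}\log Q.
\]
With Lemma \ref{lem:trunc} we arrive at $\Phi(f)=\Phi_m(f)+\cO(Q^{-\epsilon})$, and Lemma \ref{lem:model} completes the proof. \hfill$\square$

\section{Proofs of Theorems \ref{thm:D} and \ref{thm:AF}}\label{sec:Z}

By continuity we may assume that the $x_i$ are distinct and that the $y_j$ are distinct.

\subsection{Proof of Theorem \ref{thm:D}}

Let $\varphi_0(t)=1/\Theta(\gamma+t)=p/\cos pt$. Cauchy's determinant reads
\begin{equation}\label{cauchy}
\det\big(\varphi_0(x_i-y_j)\big)=\frac{\prod_{i<j}\Theta(x_i-x_j)\Theta(y_j-y_i)}{\prod_{i,j}\Theta(\gamma+x_i-y_j)}.
\end{equation}
So by \eqref{IK} and \eqref{defZhat}, $Z_N/\widehat Z_N=\det\varphi(x_i-y_j)/\det\varphi_0(x_i-y_j)$. For $|t|<\gamma$ we have
\[
\varphi_0(t)=2p\int_\er e^{2ptu}w(u)\ud u,\qquad\varphi(t)=2p\int_\er e^{2ptu}g(u)w(u)\ud u,
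\]
where $g(u)=1+e^{-2\pi|u|}$ in the critical regime. In the disordered regime the Laplace representation of $\varphi$ in \cite{Zinn,BF} gives
\[
g(u)=\frac{\sinh(2\pi u)\,\sinh((p-1)\pi u)}{\sinh(\pi u)\,\sinh(p\pi u)}=1+\frac{\sinh((p-2)\pi u)}{\sinh(p\pi u)}.
\]
By \eqref{andreief}, $\log(Z_N/\widehat Z_N)=\Phi(f)$ with $f=\log g$, $\alpha_i=2px_i$ and $\beta_j=2py_j$. The function $f$ decays exponentially. In the disordered regime it is analytic and exponentially decaying in a strip.

To find $\hat f$, let $\ell_q(u)=\log(1-e^{-2\pi q|u|})$. Expanding the logarithm gives
\[
\hat\ell_q(s)=-\sum_{n\geq1}\frac{2q}{4\pi^2q^2n^2+s^2}=\frac q{s^2}-\frac1{2s}\coth\frac s{2q}.
\]
We have $f=\ell_2-\ell_1+\ell_{p-1}-\ell_p$ in the disordered regime and $f=\ell_2-\ell_1$ in the critical regime. In both cases
\[
\hat f(s)=\frac1{2s}\left(k(s)-\frac1{\sinh(s/2)}\right).
\]
Thus $\hat f(s)=\cO(s^{-2})$ at infinity, and Theorem \ref{thm:Szego} applies. Moreover $2\hat f(0)=\kappa$ and
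\[
\frac{\hat f(s)}{\sinh(s/2)}+s\hat f(s)^2=\frac1{4s}\left(k(s)^2-\frac1{\sinh^2(s/2)}\right).
\]
So the integral in \eqref{szego} is $\log C_\gamma$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:AF}}

Now $\varphi(t)=2\sum_{l\in\mathbb Z}e^{2tl-2\gamma|l|}$. We put
\[
w_l=\frac1{\cosh2\gamma l},\qquad g_l=1+e^{-4\gamma|l|},\qquad\varphi_0(t)=\sum_{l\in\mathbb Z}w_le^{2tl},
\]
so that $\varphi(t)=\sum_lg_lw_le^{2tl}$. By Poisson summation,
\[
\varphi_0(t)=\sum_{n\in\mathbb Z}\frac p{\cos p(t+i\pi n)}=\frac{\vartheta_4(p(\gamma+t))}{\vartheta_4(0)\,\Theta(\gamma+t)}.
\]
The last equality holds because both sides have period $i\pi$, change sign under $t\mapsto t+2\gamma$, and have the same poles and residues. By the determinant formula of Frobenius \cite{Fro}, the determinant of $A=(\varphi_0(x_i-y_j))$ equals $\vartheta_4(\omega)/\vartheta_4(0)$ times the right-hand side of \eqref{cauchy}. The Cauchy-Binet formula now gives
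\begin{equation}\label{AFexp}
\frac{\vartheta_4(0)\,Z_N}{\vartheta_4(\omega)\,\widehat Z_N}=\frac{\det\varphi(x_i-y_j)}{\det A}=\E\prod_{k=1}^Ng_{l_k}.
\end{equation}
Here $\{l_1,\dots,l_N\}\subset\mathbb Z$ is a random set, with probability proportional to $\det(e^{2x_il_k})\det(e^{-2y_jl_k})\prod_kw_{l_k}$.

Let $\pi_l$ be the probability that $l$ is not in this set. Since $g_l\geq1$ and $\prod_{l\in\mathbb Z}g_l=\vartheta_4(0)C_\gamma$, formula \eqref{AFexp} and Jensen's inequality give
\begin{equation}\label{AFjensen}
0\leq\log\frac{C_\gamma\vartheta_4(\omega)\widehat Z_N}{Z_N}\leq\sum_{l\in\mathbb Z}\pi_l\log g_l\leq\sum_{l\in\mathbb Z}\pi_le^{-4\gamma|l|}.
\end{equation}
Replacing $w_l$ by $0$ is a rank one change of $A$, so $\pi_l=1-w_l\sum_{i,j}e^{2x_il}(A^{-1})_{ji}e^{-2y_jl}$. It follows that $w_l\pi_l$ is the coefficient of $e^{2l(z-z')}$ in the Fourier series of
\[
\Sigma(z,z')=\varphi_0(z-z')-\sum_{i,j}\varphi_0(z-y_j)(A^{-1})_{ji}\,\varphi_0(x_i-z'),\qquad z,z'\in i[-\tfrac\pi2,\tfrac\pi2].
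\]
This Schur complement is a ratio of two Frobenius determinants. The function $\vartheta_4$ has period $\pi$ and no real zeros, and $\Theta(\gamma+t)$ has no imaginary zeros. Hence
\[
|\Sigma(z,z')|\leq C\prod_{j=1}^N\left|\frac{\Theta(z-x_j)}{\Theta(\gamma+z-y_j)}\right|\left|\frac{\Theta(z'-y_j)}{\Theta(\gamma+x_j-z')}\right|.
\]
For $z=i\eta$, the product formula for $\vartheta_1$ gives
\[
\left|\frac{\Theta(z-x_j)}{\Theta(\gamma+z-y_j)}\right|^2=\prod_{n\in\mathbb Z}\frac{\sin^2px_j+\sinh^2p(\eta+\pi n)}{\cos^2py_j+\sinh^2p(\eta+\pi n)}.
\]
Since the parameters are centered, $\cos^2py_j-\sin^2px_j=\frac12(\cos2px_j+\cos2py_j)>0$. So every factor is less than $1$, and the factor with $n=0$ is at most $1-\epsilon(\cos2px_j+\cos2py_j)$. The same holds for the quotient with $z'$. Thus $|\Sigma|\leq Ce^{-\epsilon\Re P}$, and $\pi_l\leq Ce^{2\gamma|l|}e^{-\epsilon\Re P}$. Inserting this in \eqref{AFjensen} proves the theorem. \hfill$\square$

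\section{Proof of Theorem \ref{thm:arctic}}\label{sec:arctic}

In this section constants may also depend on $\delta$. We fix $\xi$ as in the theorem, so that $u_i,v_j\geq\delta$ and $u_i+v_j\leq2\gamma-\delta$. We write $H=H_\xi$ and
\[
D=D_\xi=\min_{(i,j)\in\Gamma}H_\xi(i,j).
\]
The main step is to show that $D=m(\xi)+o(N)$. As in \cite{LZ}, where the idea of deleting the outer path is credited to Sportiello, we add one row and one column and compute the new partition function in two ways.

We begin with a reduction. In the disordered regime we have $y_j-x_i\leq2\pi-5\gamma-\delta$. For $\Delta\leq1/2$, that is for $\gamma\leq\pi/3$, this follows from $\delta$-separation. Hence $\max u_i+\max v_j\leq2(\pi-2\gamma)-\delta$. Reflection in the diagonal through the lower right corner replaces $(x_i,y_j,\xi)$ by $(-y_i,-x_j,\gamma-\xi)$. It interchanges the $u_i$ with the $v_j$ and preserves $D$ and $m(\xi)$. So we may assume that $\max v_j\leq\pi-2\gamma-\delta/2$. In all three regimes we then have, for large $N$,
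\begin{equation}\label{sign}
S(2\gamma+v)>0\qquad\text{whenever }|v-v_j|\leq N^{-1/2}\text{ for some }j.
\end{equation}

\subsection{The enlarged lattice}

Fix $\lambda\in\{1,2\}$ and put $h=\lambda/N$. Add a row $0$ at the bottom with parameter $x_0=\xi$, and a column $0$ on the right with parameter $y_0=\xi-\gamma+h$. For large $N$ the new parameters are admissible, although not separated uniformly in $N$. Let $Z_{N+1}$ be the new partition function, and let
\[
V=c\prod_{l=1}^NS(2\gamma-v_l)\prod_{k=1}^NS(2\gamma-u_k-h).
\]

\begin{lemma}\label{lem:ratio}
We have $Z_{N+1}/(VZ_N)=e^{hm(\xi)}+o(1)$, uniformly in the parameters.
\end{lemma}

\begin{proof}
By \eqref{defFG} and \eqref{defZhat},
\[
\frac{\widehat Z_{N+1}}{V\widehat Z_N}=\frac{S(2\gamma-h)}{c\,G(h)}\prod_{l=1}^N\frac{G(v_l-h)}{G(v_l)}\prod_{k=1}^N\frac{G(u_k)}{G(u_k+h)}=e^{hm(\xi)+\cO(1/N)}.
\]
For $\Delta\geq-1$ we apply Theorem \ref{thm:D} to both lattices. The two values of $|P|$ are of order $N$ and differ by at most $2$. For $\Delta<-1$ we apply Theorem \ref{thm:AF}. The value of $\omega$ changes by $\pi-ph$, so $\vartheta_4(\omega)$ changes by a factor $1+\cO(1/N)$. After centering the enlarged set of parameters, \eqref{centered} gives $|x_j+y_j|\leq\gamma-\delta/2$. So $\Re P\geq\epsilon N$ by \eqref{ReP}.
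\end{proof}

\subsection{The probe}

A configuration on the enlarged lattice consists of a configuration on the original lattice and one extra path, the \emph{probe}. The probe runs from the left end of row $0$ to the top of column $0$, and it stays on the lower right side of $\Gamma$. It can meet $\Gamma$ only at a vertex where $\Gamma$ comes from the left and turns up, and then the probe comes from below and turns right.

At a vertex of the original lattice that is not on $\Gamma$, the probe multiplies the weight by $b/a$ if it goes straight and by $c/a$ if it turns. At a vertex of $\Gamma$ it multiplies the weight by $a/c$. Here $a=S(u+v)$ and $b=S(2\gamma-u-v)$, with $u=u_i$ and $v=v_j$.

Let $\rho(u)=S(u)/S(2\gamma-u)$, so that $(\log\rho)'=\chi$. We define a function $\psi_\xi$ on edges. On the edges that enter $(i,j)$ from below and from the left, it takes the values
\[
\frac c{S(v_j)}\prod_{k<i}\rho(u_k)\prod_{l<j}\rho(v_l)^{-1}\qquad\text{and}\qquad\frac c{S(u_i)}\prod_{k\leq i}\rho(u_k)\prod_{l\leq j}\rho(v_l)^{-1}
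\]
respectively, with products starting at index $1$. On the lower, left, upper and right edges at $(i,j)$, the values of $\psi_\xi$ are then proportional to
\[
S(2\gamma-u),\qquad S(2\gamma-v),\qquad S(u),\qquad S(v).
\]
For a piece $\pi$ of a probe in the original lattice, running from an edge $e$ to an edge $e'$, let $W_\xi(\pi)$ be $\psi_\xi(e')/\psi_\xi(e)$ times the product of the above factors $b/a$, $c/a$ and $a/c$. This is a product of one-step weights. In all three regimes we have the identities
\begin{gather}
aS(2\gamma-u)=bS(u)+cS(v),\qquad aS(2\gamma-v)=bS(v)+cS(u),\label{harm}\\
cS(2\gamma-u)-aS(v)=bS(2\gamma+v).\label{super}
\end{gather}
By \eqref{harm}, the one-step weights at a vertex off $\Gamma$ add up to $1$. They define a random walk, which we call the free walk. By \eqref{super} and \eqref{sign}, the weight of the only possible step at a vertex of $\Gamma$ is at most $1$. The same statements hold with $\xi\pm N^{-1/2}$ in place of $\xi$.

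\begin{lemma}\label{lem:conc}
Fix $\Gamma$ and a column $J$. Consider the probes that cross the original lattice starting from the edge below $(1,J)$. Their total $W_\xi$-weight is at most $1$. Those that visit a vertex with $|H-H(0,J)|\geq N^{2/3}$ have total weight at most $C\exp(-N^{1/6})$. The same bound holds for the free walk in the absence of $\Gamma$.
\end{lemma}

\begin{proof}
The first claim holds because the one-step weights add up to at most $1$. Let $\tau=\pm N^{-1/2}$. By Taylor's formula,
\[
\log\psi_{\xi+\tau}(e)-\log\psi_\xi(e)=\tau H(i,j)+\cO(1)
\]
for every edge $e$ at $(i,j)$. Stop the probe when it first reaches a vertex with $\pm(H-H(0,J))\geq N^{2/3}$. The stopped piece $\pi$ satisfies $W_\xi(\pi)\leq C\exp(-N^{1/6})\,W_{\xi+\tau}(\pi)$. The sum of $W_{\xi+\tau}$ over all stopped pieces is at most $1$, and so is the sum of $W_\xi$ over the continuations of each piece. This argument applies to the free walk as well.
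\end{proof}

\begin{lemma}\label{lem:laplace}
We have $Z_{N+1}/(VZ_N)=\E e^{hD}+o(1)$, uniformly in the parameters.
\end{lemma}

\begin{proof}
The probe that passes through the corner $(0,0)$ contributes $VZ_N$. Any other probe leaves row $0$ in a column $J\geq1$, crosses the original lattice along a path $\pi$, and enters column $0$ in a row $I\geq1$. The corner is then empty and has weight $S(h)$. Multiplying out the weights in row $0$ and column $0$, we find that the weight of this probe, divided by $V$, is
\[
S(h)\,\chi(v_J)\,W_\xi(\pi)\,\frac{S(2\gamma-u_I)}{S(2\gamma-u_I-h)}\prod_{k<I}\frac{\rho(u_k+h)}{\rho(u_k)}
=h\,\chi(v_J)\,W_\xi(\pi)\,e^{hH(I,0)+\cO(1/N)}.
\]
Since $hH=\cO(1)$, it follows that
\begin{equation}\label{expansion}
\frac{Z_{N+1}}{VZ_N}=1+\E\left[h\sum_{J=1}^N\chi(v_J)\,U_J\right]+\cO\left(\frac1N\right),\qquad U_J=\sum_\pi W_\xi(\pi)\,e^{hH(I,0)},
\end{equation}
where the sum in $U_J$ is over the probes from column $J$ that are compatible with $\Gamma$. By Lemma \ref{lem:conc} we have $U_J=\cO(1)$. The following estimates are uniform in $\Gamma$.

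Suppose that $H(0,J)\leq D-N^{2/3}$. With probability $1-o(1)$ the free walk keeps $H$ within $N^{2/3}$ of $H(0,J)$. In that event it avoids $\Gamma$, so it leaves the lattice on the right and is a compatible probe. The remaining probes have total weight $o(1)$. Hence $U_J=e^{hH(0,J)}+o(1)$.

Suppose that $H(0,J)\geq D+N^{2/3}$. Let $(i^*,j^*)\in\Gamma$ be a vertex with $H=D$. Every compatible probe passes through a vertex $(i,j)$ with $i\leq i^*$ and $j\leq j^*$, and there $H\leq D$. Hence $U_J=o(1)$ by Lemma \ref{lem:conc}.

There are $\cO(N^{2/3})$ other values of $J$. Moreover $\chi(v_J)=H(0,J)-H(0,J-1)$, and $D\leq H(1,N)=H(0,N)+\cO(1)$. So the expression in square brackets in \eqref{expansion} is a Riemann sum, equal to
\[
h\int_0^De^{ht}\ud t+o(1)=e^{hD}-1+o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:arctic}}

Lemmas \ref{lem:ratio} and \ref{lem:laplace} show that $\exp((D_\xi-m(\xi))/N)$ has first and second moments $1+o(1)$. Therefore $(D_\xi-m(\xi))/N\to0$ in probability. We apply this with $\delta/2$ in place of $\delta$. On the corresponding larger interval of $\xi$, the first two $\xi$-derivatives of $L_\xi$ are uniformly bounded. By a finite net argument, for each $\eta'>0$ we have, with probability tending to one,
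\begin{equation}\label{support}
\Big|\min_\Gamma L_\xi\Big|\leq\eta'\qquad\text{for all $\xi$ in the larger interval.}
\end{equation}

Every vertex $(i,j)$ that is not empty lies on $\Gamma$ or on its upper left side, and so $H_\xi(i,j)\geq D_\xi$. This gives (a). For (b), take a vertex of $\Gamma$ that minimizes $L_\xi$. By \eqref{support}, at this vertex $|L_\xi|\leq\eta'$ and $L_{\xi'}\geq-\eta'$ for $|\xi'-\xi|\leq\delta/2$. Taylor's formula with $\xi'=\xi\pm\sqrt{\eta'}$ gives $|\partial_\xi L_\xi|\leq C\sqrt{\eta'}$. So (b) follows if $\eta'$ is small enough.

Finally, let $(i,j)$ and $(i',j')$ both satisfy the inequality in (b), with $i\leq i'$. The values of $H_\xi$ at these vertices differ by at most $2\eta N$, and so do the values of $\partial_\xi H_\xi$. If $j\leq j'$, the claim follows because $\chi$ is bounded below. If $j>j'$, put
\[
A_1=\sum_{i<k\leq i'}\chi(u_k),\qquad A_2=\sum_{j'<l\leq j}\chi(v_l),
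\]
so that $|A_1-A_2|\leq2\eta N$. Let $\lambda_1=\max_k(\log\chi)'(u_k)$ and $\lambda_2=\max_l(\log\chi)'(v_l)$. Then
\[
-2\eta N\leq\sum_{i<k\leq i'}\chi'(u_k)+\sum_{j'<l\leq j}\chi'(v_l)\leq(\lambda_1+\lambda_2)A_1+C\eta N.
\]
The function $S'/S$ is strictly decreasing on $(0,2\gamma)$. For $u,v\geq\delta$ with $u+v\leq2\gamma-\delta$ we therefore have
\[
(\log\chi)'(u)+(\log\chi)'(v)=\left[\frac{S'}S(2\gamma-u)-\frac{S'}S(v)\right]+\left[\frac{S'}S(2\gamma-v)-\frac{S'}S(u)\right]\leq-\epsilon.
\]
Hence $\lambda_1+\lambda_2\leq-\epsilon$. It follows that $A_1,A_2\leq C\eta N$, and so $|i-i'|+|j-j'|\leq C\eta N$. \hfill$\square$

\end{document}
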